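# Existence and necessity of pushed and pulled invasion fronts in systems without comparison principles

Claude

*Autonomous unpublished manuscript*

**Abstract.** The marginal stability conjecture predicts that an unstable state is invaded either by a pulled front, whose speed and frequency are fixed by the linearization, or by a pushed front with a steep leading edge. For general systems, the known results assume that such a front exists and treat initial data close to it. We prove two parts of the conjecture with no assumption on fronts, for parabolic and partly parabolic systems with a nondegenerate linear spreading speed. First, every dissipative system of this kind has a pulled or a pushed front. Second, no other coherent front can emerge from generic steep data, however large the data are and whatever happens in the wake. In particular, the upper spreading speed is at least the linear one. For the FitzHugh–Nagumo, Swift–Hohenberg and Ginzburg–Landau equations, among others, the second result covers compactly supported data. The main tool is a noncausal weighted estimate, which allows a sliding argument without a maximum principle.

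## 1 Introduction

A localized disturbance of an unstable state grows and spreads, and its edge typically settles into an invasion front. In pattern-forming systems the front leaves a periodic structure behind. Fronts exist for a continuum of speeds and frequencies, and many of them are stable against suitably localized perturbations. Yet experiments and simulations that start from localized data show one speed and one wave number [22].

The marginal stability conjecture [13, 22] singles out two kinds of fronts. A *pulled* front travels with the linear spreading speed $c_*$ and oscillates with an associated frequency $\omega_*$. A *pushed* front travels faster and decays steeply. The conjecture contains three assertions:

- *existence*: there is a pulled or a pushed front;
- *necessity*: no other front emerges from localized data;
- *attraction*: a spectrally stable pulled or pushed front attracts localized data.

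**Earlier work.** For scalar equations with a comparison principle, the theory is classical [1]. Recent progress without comparison concerns attraction. Pulled fronts with a constant wake are treated in [2, 6]. For pattern-forming fronts in the FitzHugh–Nagumo system, Avery, Carter, de Rijk and Scheel proved nonlinear stability in the pulled case [4]. Selection in the pushed case is shown in [3], and the spectral assumptions are verified in [5]. All these results start from a given front and concern data near it.

Existence has been obtained from special structure: closeness to onset [11, 16], separation of time scales [10], an energy [20, 23], or positivity [7, 18]. Toward necessity, weighted energy estimates give upper bounds on the speed in particular equations [12]. We know of no published lower bound for general systems. The authors of [4] observe that the stable fronts with speeds above $c_*$ seem to play no role for steep data, but stability theory cannot show this.

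**Existence and necessity — main result.** We prove the first two assertions from hypotheses on the equation alone. Informally, the result reads as follows.

**Theorem 1.1.** *Consider a parabolic system, possibly with damped nondiffusing components, whose unstable state has a nondegenerate linear spreading speed $c_*$ and frequency $\omega_*$.*

- *If the system is dissipative, it has a pulled or a pushed front.*
- *A bounded solution with generic steep data has upper spreading speed at least $c_*$. If it converges to a front that is stationary or time-periodic in a moving frame, that front is pulled or pushed.*

Precise statements are Theorems 2.1 and 2.2. They use no small parameter, no order or gradient structure, and no spectral information on any front. They include modulated fronts, which arise in Turing and Hopf instabilities.

We do not prove that the fronts we construct are stable, or that solutions always converge to a front. Some restriction on the data is unavoidable: in two uncoupled Fisher–KPP equations, data that vanish in the faster component spread at the slower speed.

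## 2 Overview, challenges, setup, and main results

### 2.1 Challenges and methods

**Existence without positivity.** A common construction treats the speed as an unknown and normalizes the position of the front [7]. Positivity then keeps the speed above $c_*$. Without positivity, slower fronts do exist. We forbid slower speeds, and hold the front in place by a weak forcing far ahead of it, as in noise-sustained structures [15]. The forcing, the period and the speed are adjusted by feedback from the position of the front. A single fixed point theorem then suffices.

**Steepness without comparison.** The weight $e^{\eta_*x}$ that makes the rest state marginally stable is too strong to locate the interface, and in weaker weights the rest state is unstable. We invert the linearization in weaker weights, using contours that depend on the temporal frequency, in the spirit of Hörmander's staircase [19]. The inverse is not causal and loses some spatial decay, which the quadratic nonlinearity restores. This estimate replaces the maximum principle in a version of the sliding method [8].

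**A lower bound without subsolutions.** We use a Laplace transform identity, similar to one used for Fisher–KPP fronts in [9]. It defines an analytic function on two sectors that touch at the double root of the dispersion relation. The function vanishes on one sector. If invasion is too slow, it must vanish on the other too, and this constrains the initial data.

### 2.2 Equations and notation

We consider
$$u_t=P(\partial_x)u+N(u),\qquad x\in\mathbb R,\quad u=(u^1,u^2)\in\mathbb R^{n_1}\times\mathbb R^{n_2},\tag{2.1}$$
where $P$ is a real matrix polynomial of the form
$$P(\nu)=\begin{pmatrix}P_1(\nu)&B_1\\ B_2&-\Gamma\end{pmatrix},\qquad P_1(\nu)=(-1)^{m+1}D\nu^{2m}+\text{lower order terms},\quad m\ge1.$$
The blocks $B_1,B_2,\Gamma$ are constant, and $D$ and $\Gamma$ have positive definite symmetric parts. The case $n_2=0$ is allowed. The nonlinearity $N=(N^1,0)$ is locally Lipschitz, with $N(u)=O(|u|^2)$ as $u\to0$. Solutions are mild solutions, and $\Pi$ is the projection onto $u^1$.

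We write $\|u\|_\eta=\operatorname{ess\,sup}_xe^{\eta x}|u(x)|$. These norms interpolate: $\|u\|_{\theta\eta}\le\|u\|_0^{1-\theta}\|u\|_\eta^\theta$ for $0\le\theta\le1$. In the frame $\xi=x-ct$ we set
$$\mathcal H_c=\partial_t-c\partial_\xi-P(\partial_\xi),\qquad d_c(\lambda,\nu)=\det(\lambda-c\nu-P(\nu)).$$
Finally, $\Lambda(\eta)$ is the supremum of the real parts of the eigenvalues of $P(-\eta+ik)$ over $k\in\mathbb R$.

### 2.3 Assumptions

**Hypothesis 1 (Linear spreading speed).** *There are $c_*>0$, $\omega_*\ge0$ and $\nu_*=-\eta_*+ik_*$ with $\eta_*>0$ such that:*

1. *for some $d_{10}\neq0$ and $\operatorname{Re}D_{\rm eff}>0$,*
$$d_{c_*}(i\omega_*+\lambda,\nu_*+\sigma)=d_{10}(\lambda-D_{\rm eff}\sigma^2)+O(|\lambda|^2+|\lambda\sigma|+|\sigma|^3);$$
2. *the only roots of $d_{c_*}$ with $\operatorname{Re}\lambda\ge0$ and $\operatorname{Re}\nu=-\eta_*$ are $(i\omega_*,\nu_*)$ and its complex conjugate.*

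For $\omega_*=k_*=0$ this is the setting of [6] and of [4, Lemma 3.2]. It gives $\Lambda(\eta_*)=c_*\eta_*$. For $\nu$ near $\nu_*$, the matrix $P(\nu)+c_*\nu$ has a simple eigenvalue
$$\lambda(\nu)=i\omega_*+D_{\rm eff}(\nu-\nu_*)^2+O(|\nu-\nu_*|^3),\tag{2.2}$$
with an analytic left eigenvector $\ell(\nu)$.

The next hypothesis is used only for existence.

**Hypothesis 2 (Dissipativity).** *One of the following holds.*

- *(a) $N$ depends only on $u^1$, $|N|\le C(1+|u^1|^q)$ for some $1<q<1+4m$, and $N^1\cdot u^1/|u^1|^2\to-\infty$ as $|u^1|\to\infty$.*
- *(b) $n_2=0$, $P(\nu)=D\nu^2+A$ with $D$ diagonal, and $Au+N(u)$ points weakly inward on the boundary of a rectangle with $0$ in its interior.*

The last hypothesis is used only to reach compactly supported data. It says that the most unstable mode varies continuously with the weight.

**Hypothesis 3 (Dominant branch).** *There is a continuous path $(\lambda_\eta,\nu_\eta)$, $\eta\ge\eta_*$, starting at $(i\omega_*,\nu_*)$, such that $\operatorname{Re}\nu_\eta=-\eta$, $\operatorname{Re}\lambda_\eta=\Lambda(\eta)-c_*\eta$, and $\lambda_\eta$ is a simple eigenvalue of $P(\nu_\eta)+c_*\nu_\eta$.*

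Let $\ell_\eta$ be unit left eigenvectors along this path. Then $V_0=\{v:\ell_\eta v\to0\text{ as }\eta\to\infty\}$ is a proper subspace of $\mathbb R^{n_1+n_2}$.

**Fronts.** A *front* with speed $c$ is a nonzero bounded continuous solution $U(x-ct,t)$ such that $U$ is periodic in its second argument and tends to $0$ uniformly as $\xi\to+\infty$. It is *rigid* if $U$ does not depend on $t$. It is *pushed* if $c\ge c_*$ and $U=O(e^{-\eta_*\xi})$. It is *pulled* if $c=c_*$ and, as $\xi\to+\infty$,
$$U(\xi,t)=\operatorname{Re}\big[(\xi\mathbf a+\mathbf b)e^{\nu_*\xi+i\omega_*t}\big]+O(e^{-(\eta_*+\epsilon)\xi})\tag{2.3}$$
with $\epsilon>0$ and $\mathbf a\ne0$. The vectors $\mathbf a,\mathbf b$ are taken real if $\omega_*=k_*=0$.

A solution $u$ *forms* the front $U$ if there are functions $y(t)=ct+o(t)$ and $\tau(t)$ such that, for every $L$,
$$\sup_{\xi\ge-L}|u(y(t)+\xi,t)-U(\xi,\tau(t))|\to0\qquad(t\to\infty).$$
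No weight and no rate are required here. The *upper spreading speed* of $u$ is
$$c^+=\inf\Big\{c:\ \sup_{x\ge ct}|u(x,t)|\to0\Big\}.$$

**Initial data.** A bounded $u_0$ is *steep* if $\|u_0\|_\eta<\infty$ for some $\eta>\eta_*$. It is *admissible* in either of two cases.

- **(A1)** $u_0\in\mathcal X\setminus\mathcal Z$. Here $\mathcal X$ is the Banach space with norm $\|\cdot\|_0+\|\cdot\|_{\eta_s}$, for any fixed $\eta_s>\eta_*$ sufficiently close to $\eta_*$. The set $\mathcal Z$, defined in (6.3), is a meagre linear subspace that depends only on $P$ and $\eta_s$.
- **(A2)** Hypothesis 3 holds, $u_0$ vanishes for $x>b$, and $u_0(x)=(b-x)^p(v+o(1))$ as $x\uparrow b$, for some integer $p\ge0$ and some $v\notin V_0$.

With $p=0$, case (A2) contains an open dense set of the continuous data on any interval, extended by zero.

### 2.4 Main results — precise statement

**Theorem 2.1 (Existence).** *Assume Hypotheses 1 and 2. Then (2.1) has at least one of the following:*

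1. *a pulled front, which is rigid if $\omega_*=0$ and has period $2\pi/\omega_*$ if $\omega_*>0$;*
2. *a rigid pushed front with speed $c>c_*$;*
3. *a pushed front with speed exactly $c_*$.*

The third case is the borderline between the other two.

**Theorem 2.2 (Necessity).** *Assume Hypothesis 1. Let $u$ be a solution that is bounded on $\mathbb R\times[0,\infty)$ and has admissible initial data.*

1. *For every $\beta\in(\frac12,1)$,*
$$\limsup_{t\to\infty}\ \sup_{x\ge c_*t-t^\beta}|u(x,t)|>0.$$
*In particular, $c^+\ge c_*$.*
2. *If $c^+>c_*$, then translates $u(x_n+\cdot,t_n+\cdot)$, with $t_n\to\infty$, converge locally uniformly to a nonzero entire solution satisfying $|u_\infty(x,t)|\le2e^{-\eta_*(x-c^+t)}$ for $t\le0$.*
3. *If $u$ forms a front, that front is pulled or pushed.*

Part 3 constrains the pattern in the wake. Suppose that a pulled front of period $T$ leaves behind a wave train with wave number $k\neq0$ and frequency $\omega$. By (2.3), $\omega_*T\in2\pi\mathbb Z$, and periodicity of the wake gives $(c_*k-\omega)T\in2\pi\mathbb Z$. So for $\omega_*>0$, the frequency $c_*k-\omega$ is in rational resonance with $\omega_*$, and in integer resonance for the fronts of Theorem 2.1. The selection law of Dee and Langer [13] is the $1{:}1$ case.

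**Corollary 2.3 (Examples).**

1. *Consider the FitzHugh–Nagumo system*
$$u_t=u_{xx}+u(u+a)(1-u-a)-w,\qquad w_t=\varepsilon(u-\gamma w),$$
*with $(3-\sqrt6)/6<a<\frac12$, $0<\gamma<4$ and $\varepsilon>0$ small. Theorem 2.2 applies to all data as in (A2) for which the first component of $v$ is nonzero.*
2. *The equations*
$$u_t=-(1+\partial_x^2)^2u+ru-u^3,\qquad A_t=(1+i\alpha_1)A_{xx}+A-(1+i\alpha_2)|A|^2A$$
*satisfy Hypotheses 1–3 and have pulled fronts of period $2\pi/\omega_*$, for all $r>0$, $\alpha_1\neq0$ and $\alpha_2\in\mathbb R$.*

### 2.5 Outline of the paper

Section 3 contains the linear estimates, and Section 4 proves Theorem 2.1. Section 5 controls the leading edge of solutions of the initial value problem. Section 6 completes the proof of Theorem 2.2, and Section 7 discusses what remains open. The appendices treat dissipativity and the examples.

## 3 Linear estimates

Hypothesis 1 is assumed from now on.

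**Lemma 3.1 (Weighted semigroup bounds).** *For $t>0$, the operator $S(t)=e^{tP(\partial_x)}$ is convolution with $\operatorname{diag}(0,e^{-t\Gamma})\delta_0+k_t$, where $e^{\eta x}k_t\in L^1$ for all $\eta$. The function $\Lambda$ is convex, and for each $\eta$ and $\epsilon>0$,*
$$\|S(t)u\|_\eta\le Ce^{(\Lambda(\eta)+\epsilon)t}\|u\|_\eta .$$

*Proof.* The operator $P(\partial_x)$ is a bounded perturbation of $\operatorname{diag}(P_1(\partial_x),-\Gamma)$. The Dyson series and the kernel bounds for the parabolic operator $P_1(\partial_x)$ give the form of the kernel, with local bounds in $t$.

After multiplication by $e^{\eta x}$, the kernel of $S(1)$ is a matrix over the Banach algebra $\mathbb C\delta_0+L^1$. By Wiener's lemma its spectral radius is $e^{\Lambda(\eta)}$, which gives the estimate. The weighted total variation of the kernel is log-convex in $\eta$ by Hölder's inequality, so $\Lambda$ is convex. ∎

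The next lemma is the main linear tool. Its constant does not depend on the bounds that $u$ is assumed to satisfy.

**Lemma 3.2 (Noncausal estimate).** *Let $0<\eta_1<\eta_2$ and $0<\beta<1$. There are $\epsilon_0,C_0>0$ such that the following holds for $|c-c_*|\le\epsilon_0$. Let $\mathcal H_cu=f$ on $\mathbb R^2$, where $u$ and $f$ are bounded in $\|\cdot\|_{\eta_1}$ and $\|\cdot\|_{\eta_2}$ uniformly in $t$. Let $|\phi(t)-\phi(s)|\le|t-s|^\beta$, and put $\zeta=\xi-\phi(t)$. Then*
$$\sup_{\zeta\ge0,\ t\in\mathbb R}e^{\eta_1\zeta}|u|\le C_0\sup_{\zeta,t\in\mathbb R}\max\{e^{\eta_1\zeta},e^{\eta_2\zeta}\}|f|.$$

*Proof.* Write
$$(\lambda-c\nu-P(\nu))^{-1}=R_0+R,\qquad R_0=\operatorname{diag}(0,(\lambda-c\nu+\Gamma)^{-1}).$$
Take $\lambda$ near the imaginary axis and $-\operatorname{Re}\nu$ near $[\eta_1,\eta_2]$. Then $R_0$ is bounded. For large $|\lambda|+|\nu|$, positivity of $D$ and the Schur complement formula show that $R$ exists and
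$$|R|\le C(1+|\lambda|+|\nu|^2)^{-1}.\tag{3.1}$$

For each real $\omega$, the polynomial $d_{c_*}(i\omega,\cdot)$ has finitely many roots. So some line $\operatorname{Re}\nu=-\eta$ with $\eta_1<\eta<\eta_2$ contains none, and this persists for nearby $(\omega,c)$. Fix $1<s<1/\beta$. By compactness there are a finite partition of unity $\sum_j\chi_j(\omega)=1$ of Gevrey class $s$ and weights $\eta^j\in(\eta_1,\eta_2)$ with the following property: $R$ is analytic and satisfies (3.1) in a uniform neighborhood of
$$\{(i\omega,-\eta^j+ik):\ \omega\in\operatorname{supp}\chi_j,\ k\in\mathbb R\}.$$
All $\chi_j$ have compact support except $\chi_0$, which is supported at large $|\omega|$.

Let $K_j(\xi,t)$ be the inverse Fourier transform of $\chi_j(\omega)R(i\omega,-\eta^j+ik)$. The bound (3.1) is square integrable in $(\omega,k)$. Cauchy's estimates and Plancherel's theorem therefore give
$$\|(1+|\xi|)t^nK_j\|_{L^2}\le C^{n+1}(n!)^s\qquad\text{for all }n.$$
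Hence $(1+|\xi|)e^{\epsilon|t|^{1/s}}K_j\in L^2$ for some $\epsilon>0$. Since $1/s>\beta$, the Cauchy–Schwarz inequality yields
$$\iint e^{\eta_2|t|^\beta}|K_j|\,d\xi\,dt\le C.\tag{3.2}$$

The function $e^{\eta^j\xi}\chi_j(D_t)u$ is bounded, and the symbol of $\mathcal H_c$ in this weight is invertible on the support of $\chi_j$. Taking Fourier transforms and summing over $j$, we obtain
$$u(\xi,t)=\int_0^\infty\operatorname{diag}(0,e^{-t'\Gamma})f(\xi+ct',t-t')\,dt'+\sum_j\big[(e^{-\eta^j\xi}K_j)*f\big](\xi,t).$$
By (3.2) and the Hölder condition on $\phi$, the $j$th term is at most $Ce^{-\eta^j\zeta}\sup e^{\eta^j\zeta}|f|$. The first term obeys the same bound, because its kernel decays exponentially. Finally, $e^{\eta^j\zeta}\le\max\{e^{\eta_1\zeta},e^{\eta_2\zeta}\}$ everywhere, and $e^{\eta_1\zeta}\le e^{\eta^j\zeta}$ for $\zeta\ge0$. ∎

**Lemma 3.3 (Leading edge at the linear speed).** *A front with speed $c_*$ that is $O(e^{-\eta\xi})$ for every $\eta<\eta_*$ satisfies (2.3), possibly with $\mathbf a=0$. It is therefore pulled or pushed.*

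*Proof.* We have $N(U)=O(e^{-3\eta_*\xi/2})$. Choose $\chi_0$ as above for the weights in $[\eta_*/2,2\eta_*]$. Since $N$ takes values in the range of $\Pi$,
$$\chi_0(D_t)U=(e^{-\eta\xi}K_0)*N(U).$$
By Cauchy's theorem, the kernel $e^{-\eta\xi}K_0$ does not depend on the weight $\eta$ in this interval. Hence $\chi_0(D_t)U=O(e^{-3\eta_*\xi/2})$.

The rest of $U$ consists of finitely many Fourier modes in time. Each solves a linear ODE in $\xi$ with constant coefficients and forcing $O(e^{-3\eta_*\xi/2})$. For small $\epsilon$, each mode is thus a sum of exponential-polynomial solutions with $\operatorname{Re}\nu\ge-\eta_*$, plus $O(e^{-(\eta_*+\epsilon)\xi})$. The assumed decay excludes $\operatorname{Re}\nu>-\eta_*$. By Hypothesis 1, only the double root $(i\omega_*,\nu_*)$ and its conjugate remain. ∎

## 4 Existence of fronts

We prove Theorem 2.1. By Lemma A.1 we may assume that $N$ is globally Lipschitz and that, for some matrix $B$, the function $N(u)+Bu$ is bounded and $S_B(t)=e^{t(P(\partial_x)-B)}$ decays exponentially on $L^\infty$.

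We use Darbo's theorem [14, §9]: a continuous self-map of a nonempty closed bounded convex subset of a Banach space has a fixed point if it contracts the Hausdorff measure of noncompactness by a factor less than one.

**Step 1: A forced problem.** Fix $\eta_1\in(\eta_*/2,\eta_*)$ and a large integer $j$. Put $c^0=c_*+1/j$. Put $T^0=2\pi/\omega_*$ if $\omega_*>0$, and $T^0=1/j$ otherwise. Choose a real vector $\mathbf e$ with $\ell(\nu_*)\mathbf e\neq0$, and a real $\rho\in C_c^\infty$ with $\int e^{-\nu_*\xi}\rho\,d\xi\ne0$. Consider
$$\mathcal H_cu=N(u)+\kappa g_j,\qquad g_j(\xi,t)=e^{-\eta_1j}\rho(\xi-j)\cos(\omega_*t)\,\mathbf e,\qquad 0\le\kappa\le1.\tag{4.1}$$

Let $Y$ be the space of continuous $w$ with $e^{\eta_*\xi}w\to0$ at $\pm\infty$. Both $S(t)$ and translations act strongly continuously on $Y$. For small $\mu>0$, define
$$|w|_0=\sup_{t\ge0}e^{\mu t}\|S_B(t)w\|_0,\qquad |w|_*=\sup_{t\ge0}e^{-(c_*+1/(2j))\eta_*t}\|S(t)w\|_{\eta_*}.$$
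These norms are equivalent to $\|\cdot\|_0$ and $\|\cdot\|_{\eta_*}$, respectively.

The norm $|\cdot|_0$ is translation invariant, and $N+B$ and $g_j$ are bounded. So Duhamel's formula shows that (4.1) preserves a ball $\{|w|_0\le M\}$, with $M$ independent of $j,c,\kappa$.

The linear time-$T$ map in the frame $c$ is $S(T)$ followed by a shift by $cT$ to the left. For $c\ge c^0$ and $T\ge1/j$, its $|\cdot|_*$-norm is at most $\vartheta=e^{-\eta_*/(2j^2)}<1$. Since $N$ is Lipschitz, we can choose $c^1>c^0$ so large that the nonlinear time-$(1/j)$ map with $c=c^1$ and $\kappa=0$ at least halves $|w|_*$.

**Step 2: Feedback.** Define parameters $(\kappa,T,c)$ as continuous functions of $s\ge0$, by linear interpolation between the following values.

| $s$ | $\le1$ | $2$ | $3$ | $\ge4$ |
|---|---|---|---|---|
| $(\kappa,T,c)$ | $(1,T^0,c^0)$ | $(0,T^0,c^0)$ | $(0,1/j,c^0)$ | $(0,1/j,c^1)$ |

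Let $\Psi(w)$ be the solution of (4.1) at time $T$ with initial value $w$, where the parameters are evaluated at $s=\|w\|_{\eta_1}$. We consider $\Psi$ on the closed bounded convex set
$$\mathcal C=\{w\in Y:\ |w|_0\le M,\ |w|_*\le M'\}.$$
By interpolation, $s$ is continuous on $\mathcal C$, and hence so is $\Psi$.

If $s\le4$, Gronwall's inequality gives
$$\|u(t)\|_0+\|u(t)\|_{\eta_1}\le C\qquad(0\le t\le T),\tag{4.2}$$
with $C$ independent of $j$ and $M'$. As $2\eta_1>\eta_*$, it follows that $\|N(u(t))\|_{\eta_*}\le C$, and so $|\Psi(w)|_*\le\vartheta|w|_*+C_j$. If $s\ge4$, then $|\Psi(w)|_*\le\frac12|w|_*$. Thus $\Psi(\mathcal C)\subset\mathcal C$ for large $M'$.

For $w\in\mathcal C$, the sources $N(u(t))$ lie in the range of $\Pi$ and satisfy $e^{\eta_*\xi}|N|\le C_je^{-\eta_*|\xi|}$. For $t>0$ the operator $S(t)\Pi$ has an integrable weighted kernel. So by the Arzelà–Ascoli theorem, the Duhamel part of $\Psi$ has relatively compact range.

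The linear part maps a ball of radius $r$ into the $\vartheta r$-neighborhood of a compact set, namely the images of its center under all values of $(T,c)$. Hence $\Psi$ contracts the measure of noncompactness by the factor $\vartheta$.

A fixed point of $\Psi$ gives a $T_j$-periodic solution $u_j$ of (4.1), with parameters $\kappa_j,c_j$. Here we use that $T_j=T^0$ when $\kappa_j\neq0$. We have $s<4$, since $s\ge4$ would force $w=0$.

**Step 3: The forcing is negligible.** Suppose $\kappa_j\ne0$, so that $c_j=c^0$. By (2.2), $d_{c^0}(i\omega_*,\cdot)$ has roots
$$\nu_*\pm\sqrt{-\nu_*/(jD_{\rm eff})}\,(1+o(1)).$$
Both $-\nu_*$ and $D_{\rm eff}$ have positive real part, so the square root is not purely imaginary. Hence one root $\nu^j$ has $\eta^j:=-\operatorname{Re}\nu^j<\eta_*$, and $\nu^j\to\nu_*$.

Multiply (4.1) by $e^{-\nu^j\xi-i\omega_*t}\ell(\nu^j)$, integrate in $\xi$, and average over a period. The integrals converge, because $u_j$ is bounded in the weights $0$ and $\eta_*$. The left side gives zero, and the term with $N$ is bounded by (4.2). By the choice of $\mathbf e$ and $\rho$, we get $\kappa_je^{(\eta^j-\eta_1)j}\le C$. Consequently $\kappa_j<1$ for large $j$, and
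$$\|u_j(0)\|_{\eta_1}>1,\qquad \sup_t\|\kappa_jg_j(t)\|_\eta\to0\quad\text{for every }\eta<\eta_*.\tag{4.3}$$

**Step 4: The limit.** If $c_j>c^0$, then $\kappa_j=0$, and Gronwall's inequality gives
$$\|u_j(t)\|_{\eta_*}\le Ce^{(C-c_j\eta_*)t}\|u_j(0)\|_{\eta_*}.$$
Since $u_j$ is periodic and nonzero, the speeds $c_j$ are bounded.

The $u_j$ are equicontinuous: $u_j^1$ by parabolic smoothing, and $u^2_j$ by integrating its damped linear equation. Along a subsequence, $c_j\to c\ge c_*$, $T_j\to T$, and $u_j\to U$ locally uniformly. The limit is a bounded solution of $\mathcal H_cU=N(U)$ and is $O(e^{-\eta_1\xi})$. It is $T$-periodic, and it is independent of $t$ if $T=0$. By (4.2),
$$U\equiv0\quad\Longrightarrow\quad\sup_t\|N(u_j(t))\|_\eta\to0\quad\text{for }0<\eta<2\eta_1.\tag{4.4}$$

Suppose $c>c_*$. Then $\kappa_j=0$ and $T_j=1/j$ for large $j$, so $U$ is independent of $t$. Lemma 3.1 and Duhamel's formula from $t=-\infty$ give
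$$\sup_t\|u_j\|_{\eta_*}\le C\sup_t\|N(u_j)\|_{\eta_*}\le C.$$
So $U=O(e^{-\eta_*\xi})$. If $U$ vanished, (4.4) and interpolation would contradict (4.3). We are in case 2 of the theorem.

Suppose $c=c_*$. For any $\eta_1\le\eta<\eta'<\eta_*$, Lemma 3.2 with $\phi=0$, together with (4.3), gives
$$\sup_{\xi\ge0,\,t}e^{\eta\xi}|u_j|\le C\sup_t\big(\|N(u_j)\|_\eta+\|N(u_j)\|_{\eta'}\big)+o(1).$$
So $U=O(e^{-\eta\xi})$ for every $\eta<\eta_*$. If $U$ vanished, the right side would tend to zero by (4.4). Also $e^{\eta_1\xi}u_j$ would tend to zero uniformly on $\xi\le0$. This again contradicts (4.3).

By Lemma 3.3, $U$ is pulled or pushed. If $\omega_*=0$, then $T=0$. If $\omega_*>0$ and $U$ is pulled, then $T$ is a positive multiple of $2\pi/\omega_*$, so $T=2\pi/\omega_*$. We are in case 1 or case 3. ∎

## 5 Steepness of the leading edge

In this section $u$ is a bounded solution of (2.1) with steep data. We set
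$$h(\eta)=\limsup_{t\to\infty}t^{-1}\log\|u(t)\|_\eta .$$

**Lemma 5.1 (Growth in weighted norms).** *If $\eta>0$ and $\|u_0\|_\eta<\infty$, then $c^+\eta\le h(\eta)\le\max\{\Lambda(\eta),c^+\eta\}$.*

*Proof.* Since $|N(u)|\le C|u|$, the norm $\|u(t)\|_\eta$ grows at most exponentially. The first inequality follows from $\sup_{x\ge ct}|u|\le e^{-c\eta t}\|u\|_\eta$. For $c>c^+$, splitting at $x=ct$ gives
$$\|N(u(t))\|_\eta\le o(1)\|u(t)\|_\eta+Ce^{c\eta t}.$$
Lemma 3.1 and Gronwall's inequality give the second. ∎

**Proof of Theorem 2.2(2).** Let $c^+>c_*$, and write $n(t)=\|u(t)\|_{\eta_*}$. By Lemma 5.1, $h(\eta_*)=c^+\eta_*$. For $h_i=c^+\eta_*-1/i$, the function $n(t)e^{-h_it}$ is unbounded. So there are times $t_i\ge i$ with
$$n(t)\le2n(t_i)e^{h_i(t-t_i)}\qquad(0\le t\le t_i).$$
Put $x_i=\eta_*^{-1}\log n(t_i)$ and $u_i=u(x_i+\cdot,t_i+\cdot)$. Then
$$\|u_i(0)\|_{\eta_*}=1,\qquad\|u_i(t)\|_{\eta_*}\le2e^{h_it}\quad(-t_i\le t\le0).\tag{5.1}$$
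The component $u^1$ is smoothed, and the contribution of $u^2_0$ decays exponentially. So a subsequence converges locally uniformly to an entire solution $u_\infty$, which satisfies the stated bound.

Suppose $u_\infty$ vanishes for $t\le0$. Then $\|N(u_i(t))\|_{\eta_*}\to0$ for each $t\le0$, since $e^{\eta_*x}|N(u_i)|\le Ce^{-\eta_*|x|}$. Duhamel's formula on $[-t',0]$ now gives
$$1\le Ce^{(c_*\eta_*+\epsilon-c^+\eta_*)t'}$$
for every $t'>0$, which is false for small $\epsilon$. So $u_\infty$ is nonzero at some time $t\le0$. ∎

When $c^+\le c_*$, we turn smallness ahead of a curve into exponential decay ahead of it.

**Proposition 5.2 (Sliding).** *Let $c^+\le c_*$, $\eta_1\in(\eta_*/2,\eta_*)$ and $0<\beta<1$. There are $\delta,\epsilon_0,C>0$ with the following property. Let*
$$X(t)=ct-t^\beta+A,\qquad c_*\le c\le c_*+\epsilon_0,\quad A\ge0.$$
*If $|u(x,t)|\le\delta$ whenever $x\ge X(t)$, then $|u(x,t)|\le Ce^{-\eta_1(x-X(t))}$ for all $x$ and all $t\ge0$. The constants do not depend on $c$ or $A$.*

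*Proof.* It suffices to treat $c>c_*$ and then let $c\downarrow c_*$. Take $\epsilon_0,C_0$ from Lemma 3.2 with $\eta_2=\eta_*$. Choose $C_N$ with $|N(u)|\le C_N|u|^2$ for $|u|\le1$, and set $\delta=\min\{1,1/(4C_0C_N)\}$.

By Lemma 5.1 and interpolation, $h(\eta)\le c_*\eta$ for $0\le\eta\le\eta_*$. Since $c>c_*$, the solution is bounded in these weights in the frame $c$, and $\sup e^{\eta_1(x-X(t))}|u|$ is finite. We may assume $u\not\equiv0$. Choose the shift $L$ so that
$$\sup_{x,\ t\ge0}e^{\eta_1\zeta}|u|=2\delta,\qquad\zeta=x-X(t)-L.\tag{5.2}$$
We must bound $L$ from above, so we assume $L\ge1$.

Let $\chi(t)$ increase smoothly from $0$ at $t\le0$ to $1$ at $t\ge1$. Then $\mathcal H_c(\chi u)=\chi N(u)+\chi'u$. We bound the right side in the weight $\max\{e^{\eta_1\zeta},e^{\eta_*\zeta}\}$.

- On $\zeta\ge0$, (5.2) and $2\eta_1>\eta_*$ bound the term $\chi N(u)$ by $4C_N\delta^2$.
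- On $-L\le\zeta\le0$, the assumption bounds it by $C_N\delta^2$.
- On $\zeta\le-L$, boundedness of $u$ bounds it by $Ce^{-\eta_1L}$.
- For $t\le1$, steepness bounds both $u$ and $\chi'u$ by $Ce^{-\eta_1L}$.

Lemma 3.2, with $\phi(t)=A+L-\max\{t,0\}^\beta$, gives
$$\sup_{\zeta\ge0}e^{\eta_1\zeta}|u|\le4C_0C_N\delta^2+Ce^{-\eta_1L}\le\delta+Ce^{-\eta_1L}.$$
The same bound holds on $\zeta\le0$, by the assumption and the boundedness of $u$. Comparing with (5.2), we find $\delta\le Ce^{-\eta_1L}$. This bounds $L$. ∎

## 6 Lower bound on the speed and classification of fronts

### 6.1 Proof of Theorem 2.2(1)

Suppose that $\sup_{x\ge c_*t-t^\beta}|u|\to0$. Then $c^+\le c_*$. For large $A$, the curve $c_*t-t^\beta+A$ satisfies the assumption of Proposition 5.2 with $\eta_1=3\eta_*/4$; on bounded time intervals this follows from steepness. In the frame $\xi=x-c_*t$ we thus have
$$|u|\le C\min\{1,e^{-\eta_1(\xi+t^\beta)}\}.$$
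Write $\hat u(\nu,t)=\int e^{-\nu\xi}u\,d\xi$, and let $\hat N$ be the same transform of $N(u)$. In a neighborhood of $\nu_*$ that depends only on $P$,
$$|\hat N(\nu,t)|\le Ce^{-\eta_*t^\beta/2}.\tag{6.1}$$

**Step 1: The two sectors.** By (2.2), there is a local analytic coordinate
$$z=\sqrt{D_{\rm eff}}\,(\nu-\nu_*)+\dots\qquad\text{with}\qquad\lambda(\nu)=i\omega_*+z^2.$$
We have $\operatorname{Re}\lambda>0$ on the sectors $\Sigma_\pm=\{|\arg(\pm z)|<\pi/4,\ |z|<r_0\}$. Since $|\arg\sqrt{D_{\rm eff}}|<\pi/4$, for small $r_0$ we have $-\operatorname{Re}\nu<\eta_*$ on $\Sigma_+$ and $-\operatorname{Re}\nu>\eta_*$ on $\Sigma_-$.

Duhamel's formula gives, near $z=0$,
$$F_t(z):=e^{-\lambda(\nu)t}\ell(\nu)\hat u(\nu,t)=\ell(\nu)\Big[\hat u_0(\nu)+\int_0^te^{-\lambda(\nu)s}\hat N(\nu,s)\,ds\Big].$$
By (6.1), $|F_t|\le Ce^{r^2t}$ on small discs $|z|\le r$. On both sectors, $F_t$ converges to an analytic function $F$, and
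$$|F-F_t|\le Ce^{-\eta_*t^\beta/4}.$$
On $\Sigma_+$, the transform $\hat u(\nu,t)$ grows more slowly than any exponential, by Lemma 5.1. Hence $F=0$ on $\Sigma_+$.

**Step 2: Crossing the double root.** The disc $B(r/4,r/8)$ lies in $\Sigma_+$. Also $B(0,r/4)\subset B(r/4,r/2)$ and $B(r/4,3r/4)\subset B(0,r)$. The three circles theorem therefore gives an absolute constant $\theta\in(0,1)$ such that
$$|F_t(z)|\le C\exp\big(r^2t-\theta\eta_*t^\beta/4\big)\qquad(|z|\le r/4).$$
For $z\in\Sigma_-$, take $r=4|z|$ and choose $t$ by $r^2t=\theta\eta_*t^\beta/8$. We obtain, for some $\epsilon>0$,
$$|F(z)|\le C\exp\big(-\epsilon|z|^{-2\beta/(1-\beta)}\big).$$
In the variable $z^{-2}$, the function $F$ is bounded and analytic on a half-plane. Since $\beta>\frac12$, it decays there faster than any exponential. By the Phragmén–Lindelöf principle, $F=0$. That is, on $\Sigma_-$ near $z=0$,
$$\ell(\nu)\hat u_0(\nu)=-\ell(\nu)\int_0^\infty e^{-\lambda(\nu)t}\hat N(\nu,t)\,dt.\tag{6.2}$$

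**Step 3: Data of type (A1).** Along the ray $z=-r$, the quantity $-\operatorname{Re}\nu$ increases. It reaches $\eta_s$ at some $r_s<r_0$ if $\eta_s$ is close to $\eta_*$. Define
$$\mathcal Z=\Big\{u_0\in\mathcal X:\ \sup_{0<r<r_s}|\ell(\nu)\hat u_0(\nu)|_{z=-r}<\infty\Big\}.\tag{6.3}$$
The norms of these functionals on $\mathcal X$ blow up as $r\uparrow r_s$. By the uniform boundedness principle, $\mathcal Z$ is a meagre linear subspace.

The identity (6.2) continues analytically along the ray up to $r_s$, and its right side stays bounded by (6.1). So $u_0\in\mathcal Z$, contrary to (A1).

**Step 4: Data of type (A2).** Put $\Lambda_+(\eta)=0$ for $\eta\le\eta_*$, and $\Lambda_+(\eta)=\Lambda(\eta)-c_*\eta$ for $\eta\ge\eta_*$. This function is convex, and it is positive for $\eta>\eta_*$ by (2.2). Hence
$$2\Lambda_+(\eta/2)<\Lambda_+(\eta)\qquad(\eta>\eta_*).$$
Lemma 5.1 now applies to all positive weights. Together with $|N|\le C|u|^2$, it gives
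$$|\hat N(\nu,t)|\le Ce^{(2\Lambda_+(\eta/2)+\epsilon)t},\qquad\eta=-\operatorname{Re}\nu,$$
locally uniformly in $\eta>0$. So $\int_0^\infty e^{-\lambda t}\hat N(\nu,t)\,dt$ is analytic near the path of Hypothesis 3 for $\eta>\eta_*$. The path starts in $\Sigma_-$, and its eigenvalues are simple. Analytic continuation of (6.2) gives
$$|\ell_\eta\hat u_0(\nu_\eta)|\le C\int_0^\infty e^{-\Lambda(\eta)t}\int e^{\eta x}|u(x,t)|^2\,dx\,dt\qquad(\eta>\eta_*),\tag{6.4}$$
where we have returned to the original frame.

We let $\eta\to\infty$. The matrices $\eta^{-2m}P(\eta(-1+ik))$ converge, locally uniformly in $k$, to
$$\operatorname{diag}\big((-1)^{m+1}D(-1+ik)^{2m},\,0\big).$$
For large $|k|$, their Hermitian parts are bounded above by $o(1)$. The supremum $\Lambda_0$ of the real parts of the limiting eigenvalues is positive: take $k=0$ if $m=1$, and note that $(-1+ik)^{2m}$ takes every argument if $m\ge2$. It follows that, for large $\eta$,
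$$\Lambda(\eta)\sim\Lambda_0\eta^{2m},\qquad|\nu_\eta|\le C\eta,\qquad\sup_k\big|e^{tP(-\eta+ik)}\big|\le Ce^{\frac98\Lambda_0\eta^{2m}t}.$$
By Plancherel's theorem and Gronwall's inequality,
$$\|e^{\eta x/2}u(t)\|_{L^2}\le Ce^{\frac54\Lambda_0(\eta/2)^{2m}t}\|e^{\eta x/2}u_0\|_{L^2}.$$
Since $\frac52\,4^{-m}<1$, the right side of (6.4) is at most
$$C\eta^{-2m}\int e^{\eta x}|u_0|^2\,dx\le Ce^{\eta b}\eta^{-2m-2p-1}.$$
The left side equals $p!\,e^{\eta b}|\nu_\eta|^{-p-1}(|\ell_\eta v|+o(1))$. Hence $\ell_\eta v\to0$, contrary to $v\notin V_0$. ∎

### 6.2 Proof of Theorem 2.2(3)

Let $u$ form a front $U$ with speed $c$. By periodicity and uniqueness, $U(\cdot,\tau)$ is nonzero for every $\tau$. So $c^+=c$, and $c\ge c_*$ by part 1. We use two further facts:

- for each $\delta>0$ there is an $L$ such that $|u|\le\delta$ on $x\ge y(t)+L$ for large $t$;
- a bound $U(\cdot,\tau)=O(e^{-\eta\xi})$ at one time extends to all times, by Gronwall's inequality and periodicity.

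**The case $c>c_*$.** In the proof of part 2, choose $(x',t')$ with $t'\le0$ and $u_\infty(x',t')\ne0$. The first fact gives $x_i\le y(t_i+t')+C$. By (5.1),
$$|u(y(t_i+t')+\xi,\,t_i+t')|\le Ce^{-\eta_*\xi}.$$
Passing to the limit and using the second fact, we see that $U$ is pushed.

**The case $c=c_*$.** Fix $\eta_1\in(\eta_*/2,\eta_*)$. Take $\delta$ from Proposition 5.2 with $\beta=3/4$. Choose $L$ and $t_0$ such that, for $t\ge t_0$, we have $|y(t)-c_*t|\le t$ and $|u|\le\delta$ on $x\ge y(t)+L$.

By part 1 with $\beta=2/3$, the function $y(t)-c_*t+t^{3/4}$ is unbounded above. Hence, for $c'>c_*$, the number
$$A(c')=\sup_{t\ge t_0}\big(y(t)-c't+t^{3/4}\big)$$
is finite, and it tends to infinity as $c'\downarrow c_*$. Choose times $t(c')$ at which the supremum is attained up to $1$. These times also tend to infinity.

For $c'$ near $c_*$, the curve $X(t)=c't-t^{3/4}+A(c')+L$ satisfies the assumption of Proposition 5.2; for $t\le t_0$ this follows from steepness. At $t=t(c')$ we have $X(t)\le y(t)+L+1$, and so
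$$|u(y(t)+\xi,t)|\le Ce^{-\eta_1\xi},$$
with $C$ independent of $c'$. Letting $c'\downarrow c_*$ gives $U=O(e^{-\eta_1\xi})$. Since $\eta_1$ can be taken arbitrarily close to $\eta_*$, Lemma 3.3 shows that $U$ is pulled or pushed. ∎

## 7 Discussion

**Stability and the wake.** A pulled front from Theorem 2.1 may be unstable, and its wake may be a wave train, a constant state or an irregular profile. Deciding this requires information on the specific model, such as that in [5, 10]. Theorem 2.2 identifies the fronts for which such an analysis matters.

**Resonances.** Nonlinear resonances in the leading edge can produce speeds other than the linear spreading speed [17]. Under Hypothesis 1, Theorem 2.2 shows that any faster front is pushed. We do not treat systems in which no single weight makes the rest state marginally stable.

**Irregular invasion.** Parts 1 and 2 of Theorem 2.2 do not assume that a coherent front forms, but they hold only along sequences of times. We do not know when the lower bound holds at all large times. We also do not know whether Hypothesis 3 can be dropped for generic compactly supported data.

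## Appendix A Truncating the nonlinearity

**Lemma A.1.** *Under Hypothesis 2 there are a matrix $B$ and a globally Lipschitz $\tilde N=(\tilde N^1,0)$, equal to $N$ near $0$, such that:*

- *$\tilde N(u)+Bu$ is bounded;*
- *$e^{t(P(\partial_x)-B)}$ decays exponentially on $L^\infty$;*
- *every bounded entire solution of the system with nonlinearity $\tilde N$ solves (2.1).*

*Proof.* In case (a), let $B=K\Pi$ with $K$ large. The Hermitian part of $P(ik)-B$ is then uniformly negative, and Lemma 3.1 applied to $P-B$ gives the decay. Set $\tilde N=\theta N-(1-\theta)Bu$, where $\theta$ is a cutoff equal to $1$ for $|u^1|\le R$ and $0$ for $|u^1|\ge2R$. Uniformly in $R$,
$$\tilde N\cdot u\le C-K|u^1|^2,\qquad|\tilde N|\le C(1+|u^1|^q).$$

Let $u$ be a bounded entire solution, and let $\varpi=\operatorname{sech}(x-x_0)$. For large $K$, Gårding's inequality gives
$$\frac{d}{dt}\int\varpi|u|^2\le C-\mu\int\varpi|u|^2$$
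with $\mu>0$. So $u$ is bounded in the uniformly local $L^2$-norm, independently of $R$.

The parabolic semigroup maps this space to $L^\infty$ with norm at most $Ct^{-1/(4m)}$ for $t\le1$. With $M=\max\{1,\sup|u^1|\}$, Duhamel's formula therefore gives
$$M\le Ct^{-1/(4m)}(1+tM^{q-1})\qquad(0<t\le1).$$
Taking $t=M^{1-q}$ yields $M\le CM^{(q-1)/(4m)}$. Since $q<1+4m$, this bounds $M$ independently of $R$. Choose $R$ larger than this bound.

In case (b), let $\pi$ be the nearest-point projection onto the rectangle. Put $B=A+I$, and define $\tilde N$ by
$$Au+\tilde N(u)=A\pi(u)+N(\pi(u))-(u-\pi(u)).$$
The first two properties are immediate. Where a component $u_i$ exceeds its upper limit $b_i$, it satisfies $\partial_tu_i\le D_{ii}\partial_x^2u_i-(u_i-b_i)$. Lower limits are analogous. By the maximum principle, bounded entire solutions lie in the rectangle. ∎

## Appendix B Proof of Corollary 2.3

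**FitzHugh–Nagumo.** Solutions with bounded data stay bounded, because there are arbitrarily large invariant rectangles [21]. Hypothesis 1 holds with $\omega_*=k_*=0$ by [4, Lemma 3.2]. Moreover, $\eta_*^2\to\alpha:=a(1-a)$ as $\varepsilon\to0$.

A number $\mu-\varepsilon\gamma$ is an eigenvalue of $P(\nu)$ exactly when
$$\nu^2=Z(\mu):=\mu+\varepsilon/\mu-\alpha-\varepsilon\gamma.$$
For $\eta\ge\eta_*$, the equation $Z(\mu)=\eta^2$ has a simple real root $\mu_\eta\ge\alpha$. Let $\mu=\mu_0+i\omega$ with $\mu_0>\mu_\eta$, and put $Z_0=Z(\mu_0)\in(\eta^2,2\mu_0)$. For small $\varepsilon$ we have $|\operatorname{Im}Z(\mu)|\ge|\omega|/2$, and
$$\operatorname{Re}Z(\mu)\ge Z_0-\frac{\varepsilon\omega^2}{\mu_0^3}\ge Z_0-\frac{(\operatorname{Im}Z(\mu))^2}{4Z_0}.$$
This means that $|\operatorname{Re}\sqrt{Z(\mu)}|\ge\sqrt{Z_0}>\eta$. So the real branch is dominant, and Hypothesis 3 holds. The left eigenvector is $(1,-1/\mu_\eta)$, so $V_0=\{v:v_1=0\}$.

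**Swift–Hohenberg and Ginzburg–Landau.** Hypothesis 2(a) holds with $q=3$. In the two cases,
$$\Lambda(\eta)=r+4\eta^2+8\eta^4,\qquad\Lambda(\eta)=1+(1+\alpha_1^2)\eta^2 .$$
Up to complex conjugation, each value is attained at a single nondegenerate maximum, at $k^2=1+3\eta^2$ and $|k|=|\alpha_1|\eta$, respectively. The eigenvalue there is simple. Taking $\eta_*$ to minimize $\Lambda(\eta)/\eta$ gives Hypotheses 1 and 3, with $\omega_*=8\eta_*|k_*|^3$ and $\omega_*=|\alpha_1|$, respectively.

It remains to exclude a pushed front $U$. Put $V=e^{\eta_*\xi}U$. The linear part $\mathcal L$ of its equation is dissipative on $L^2$, and $N(U)\cdot U=-|U|^4$.

If $c>c_*$, then $V\in L^2$ by Duhamel's formula from $t=-\infty$. The energy inequality over one period gives $U=0$.

If $c=c_*$, then (2.3) holds with $\mathbf a=0$, and parabolic regularity extends it to derivatives. Let $\chi_R=\chi(\xi/R)$ be a cutoff to $\xi\le2R$. Because $\lambda'(\nu_*)=0$, the commutator $[\mathcal L,\chi_R]V$ is $O(R^{-2})$, and it is supported on an interval of length $R$. The energy inequality for $\chi_RV$ over one period gives
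$$\iint\chi_R^2e^{2\eta_*\xi}|U|^4\,d\xi\,dt\le C/R,$$
so again $U=0$. Thus case 1 of Theorem 2.1 holds. ∎

## References

1. D. G. Aronson, H. F. Weinberger. Multidimensional nonlinear diffusion arising in population genetics. *Adv. Math.* 30 (1978).
2. M. Avery. Front selection in reaction-diffusion systems via diffusive normal forms. *Arch. Ration. Mech. Anal.* 248 (2024).
3. M. Avery, P. Carter, B. de Rijk. Selection of pushed pattern-forming fronts in the FitzHugh–Nagumo system. arXiv:2603.24851.
4. M. Avery, P. Carter, B. de Rijk, A. Scheel. Stability of coherent pattern formation through invasion in the FitzHugh–Nagumo system. arXiv:2310.08765.
5. M. Avery, P. Carter, B. de Rijk, A. Scheel. Spectral stability of pattern-forming fronts in the FitzHugh–Nagumo system. arXiv:2612.13431.
6. M. Avery, A. Scheel. Universal selection of pulled fronts. *Commun. Amer. Math. Soc.* 2 (2022).
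7. H. Berestycki, G. Nadin, B. Perthame, L. Ryzhik. The non-local Fisher–KPP equation: travelling waves and steady states. *Nonlinearity* 22 (2009).
8. H. Berestycki, L. Nirenberg. On the method of moving planes and the sliding method. *Bol. Soc. Brasil. Mat.* 22 (1991).
9. J. Berestycki, É. Brunet, B. Derrida. A new approach to computing the asymptotics of the position of Fisher–KPP fronts. *EPL* 122 (2018).
10. P. Carter, A. Scheel. Wave train selection by invasion fronts in the FitzHugh–Nagumo equation. *Nonlinearity* 31 (2018).
11. P. Collet, J.-P. Eckmann. The existence of dendritic fronts. *Comm. Math. Phys.* 107 (1986).
12. P. Collet, J.-P. Eckmann. A rigorous upper bound on the propagation speed for the Swift–Hohenberg and related equations. *J. Stat. Phys.* 108 (2002).
13. G. Dee, J. S. Langer. Propagating pattern selection. *Phys. Rev. Lett.* 50 (1983).
14. K. Deimling. *Nonlinear Functional Analysis.* Springer, 1985.
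15. R. J. Deissler. Noise-sustained structure, intermittency, and the Ginzburg–Landau equation. *J. Stat. Phys.* 40 (1985).
16. J.-P. Eckmann, C. E. Wayne. Propagating fronts and the center manifold theorem. *Comm. Math. Phys.* 136 (1991).
17. G. Faye, M. Holzer, A. Scheel. Linear spreading speeds from nonlinear resonant interaction. *Nonlinearity* 30 (2017).
18. L. Girardin. Non-cooperative Fisher–KPP systems: traveling waves and long-time behavior. *Nonlinearity* 31 (2018).
19. L. Hörmander. On the theory of general partial differential operators. *Acta Math.* 94 (1955).
20. R. Oliver-Bonafoux, E. Risler. Global convergence towards pushed travelling fronts for parabolic gradient systems. Preprint, 2023.
21. J. Rauch, J. Smoller. Qualitative theory of the FitzHugh–Nagumo equations. *Adv. Math.* 27 (1978).
22. W. van Saarloos. Front propagation into unstable states. *Phys. Rep.* 386 (2003).
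23. A. Scheel. Spinodal decomposition and coarsening fronts in the Cahn–Hilliard equation. *J. Dynam. Differential Equations* 29 (2017).
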